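\documentclass[11pt,letterpaper]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}
\usepackage{parskip}

\theoremstyle{plain}
\newtheorem{thmA}{Theorem}
\newtheorem{lemma}{Lemma}[subsection]
\newtheorem{thm}[lemma]{Theorem}
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{cor}[lemma]{Corollary}
\newtheorem*{thm*}{Theorem}
\theoremstyle{definition}
\newtheorem{remark}[lemma]{Remark}
\newtheorem*{question}{Question}
\numberwithin{equation}{subsection}

\newcommand{\bA}{\mathbb{A}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\ol}[1]{\overline{#1}}
\DeclareMathOperator{\Aut}{Aut}
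\DeclareMathOperator{\SAut}{SAut}
\DeclareMathOperator{\Conf}{Conf}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Hur}{Hur}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\dv}{div}

\title[Spectral Gaps for the Hurwitz Action]{Spectral Gaps for the Hurwitz Action of the Braid Group on Finite Groups of Bounded Exponent}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G$ be a finite group and $H_n(G)$ the permutation group through which the braid group $B_n$ acts on $G^n$. We prove that the Cayley graph of $H_n(G)$ with respect to the Artin generators has spectral gap at least $cn^{-14}$, where $c>0$ depends only on the exponent of $G$. This is a form of nonabelian superstrong approximation for braid groups, which do not have property (T). Some polynomial loss in $n$ and some dependence on the exponent are both unavoidable. A similar bound holds for a class of monodromy groups that includes subgroups of infinite index. The proof does not identify $H_n(G)$, whose order can be doubly exponential in $n$. It combines a patching description of Hurwitz spaces with the positivity of N\'eron--Tate heights.
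\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Nonabelian Superstrong Approximation}
Let $G$ be a finite group and $n\ge3$. The braid group $B_n$, with Artin generators $\sigma_1,\dots,\sigma_{n-1}$, acts on $G^n$ by the Hurwitz moves
\[
\sigma_i:(\dots,g_i,g_{i+1},\dots)\longmapsto(\dots,g_ig_{i+1}g_i^{-1},g_i,\dots).
\]
We write $H_n(G)$ for its image in $\Sym(G^n)$. The induced action on the set $G^n/G$ of tuples up to simultaneous conjugation is the monodromy of the Hurwitz space of $G$-covers of the affine line with $n$ branch points.

The groups $H_n(G)$ vary a great deal with $G$. A nontrivial abelian group gives $S_n$, and dihedral groups lead to symplectic groups over finite rings. For nonabelian simple $G$ and large $n$, Roberts and Venkatesh \cite{RV}, following Dunfield and Thurston \cite{DT}, found alternating groups of degree exponential in $n$. We know of no description of $H_n(G)$ for general $G$.

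For linear groups, superstrong approximation says that under mild hypotheses the congruence quotients have Cayley graphs with a uniform spectral gap \cite{BG,SGV}. Ellenberg \cite[\S4]{Ell} asked for a nonabelian version, in which a group of automorphisms of the free group $F_n$ acts on the surjections from $F_n$ to finite groups. He states the question for $\Aut(F_n)$, and for the subgroup $B_n$ we put it in the following quantitative form. Let $\lambda_1(n,G)$ be the smallest nonzero eigenvalue of
\[
\Delta=\frac1{2(n-1)}\sum_{i=1}^{n-1}(2-\sigma_i-\sigma_i^{-1})
\]
on the regular representation of $H_n(G)$, where $G\ne1$. This number bounds from below the spectral gap of every braid orbit in $(G^n)^k$, for all $k$ at once.

\begin{question}
For which families of finite groups $G$ is $\lambda_1(n,G)$ bounded below by a fixed negative power of $n$? In particular, is this so for every fixed $G$?
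\end{question}

One cannot ask for a bound independent of $n$. The action on tuples with a single nontrivial entry makes $S_n$ a quotient of $H_n(G)$, and so $\lambda_1(n,G)=O(n^{-3})$. Nor can one allow all finite groups, even for a single $n$. The pure braid group $P_n$ surjects onto $\bZ$, and by the congruence subgroup property \cite{DDH,Asa,McR} every finite quotient of $B_n$ is a quotient of some $H_n(G)$. Hence $\inf_G\lambda_1(n,G)=0$. We show that a bound on the exponent is enough.

\begin{thmA}[see Theorem~\ref{thm:B} below]\label{thm:A}
For every integer $e\ge2$ there is a $c>0$ such that
\[
\lambda_1(n,G)\ge c\,n^{-14}
\]
for all $n\ge3$ and all nontrivial finite groups $G$ of exponent dividing $e$.
\end{thmA}

By the usual spectral estimates, the Cayley graph of $H_n(G)$ then has diameter $O_e(n^{14}\log|H_n(G)|)$. Likewise, the lazy random walk on any braid orbit in $(G^n)^k$ is within $\epsilon$ of uniform after $O_e\big(n^{14}(kn\log|G|+\log(1/\epsilon))\big)$ steps.

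The closest earlier result concerns the subgroup $\SAut(F_n)$ of index two in $\Aut(F_n)$, which is generated by the Nielsen transvections. Lubotzky and Pak \cite{LP} observed that property (T) would control all of its finite quotients, and property (T) was later established with good constants.

\begin{thm*}[Kaluba, Kielak, Nowak \cite{KKN}]
There is a $c>0$ such that, for $n\ge6$, the Cayley graph of every finite quotient of $\SAut(F_n)$ with respect to the Nielsen transvections has normalized spectral gap at least $c/n$.
\end{thm*}

This route is closed for braid groups, since they surject onto $\bZ$. A second route is to identify the finite group and compare the given generators with ones known to expand. This is how Chen, Haah, Haferkamp, Liu, Metger and Tan \cite{CHH} derive a polynomial gap for random reversible circuits from Kassabov's expanding generators of alternating groups \cite{Kas}. To apply it here, one would first have to determine $H_n(G)$ for every $G$.

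We use the arithmetic of the Hurwitz space instead. Near a configuration in which the branch points collide as completely as possible, every $G$-cover is glued from three-point covers, and if the exponent is bounded these are all induced from a single curve. Consequently the whole fiber of the Hurwitz space there is rational over one number field, and the $p$-adic radii on which its sheets stay separate are bounded below independently of $n$ and $G$. An integer-valued function of sum zero on this fiber is then a rational divisor of degree zero. If the function were almost invariant under monodromy, the divisor would have negative N\'eron--Tate height.

More precisely, we prove the following.

\begin{thmA}[see \S\ref{ss:finish}]\label{thm:B}
For every $e\ge2$ there is a $c>0$ with the following property. Let $n\ge3$, let $G$ be a finite group of exponent dividing $e$, and let $V$ be an orthogonal representation of $H_n(G)$. If $f\in V$ is orthogonal to the invariant vectors, then
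\[
\max_i\|\sigma_if-f\|\ge\frac{c}{n^6\log n}\|f\|.
\]
\end{thmA}

The argument takes place on a curve in the configuration space, and it makes no assumption on the size of the monodromy group of that curve. Call a tuple $t=(t_1,\dots,t_{n-1})$ of polynomials in $\bZ[z]$ \emph{$e$-degenerate} if
\[
t_i\equiv z^{ei}\pmod{z^{ei+1}}\qquad(1\le i\le n-1).
\]
Let $Z_t$ be the finite set of nonzero $z\in\bC$ at which two of the $n$ numbers $0,t_1(z),\dots,t_{n-1}(z)$ coincide. These numbers define a homomorphism $\pi_1(\bC^\times-Z_t,z_0)\to P_n$, where $z_0$ is a small positive real number. Let $\Gamma_t$ be its image.

\begin{thmA}[see \S\ref{ss:proofC}]\label{thm:C}
For every $e\ge2$ there is a $c>0$ with the following property. Let $n\ge3$, and let $t$ be an $e$-degenerate tuple whose degrees are at most $d$ and whose coefficients have absolute value at most $h\ge2$. Let $G$ be a finite group of exponent dividing $e$, and let $V$ be an orthogonal representation of $B_n$ which factors through the action on $G^n/G$. If $f\in V$ is orthogonal to the $\Gamma_t$-invariant vectors, then some $\gamma\in\Gamma_t$ of length at most $2dn^2$ in the Artin generators satisfies
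\[
\|\gamma f-f\|\ge\frac{c}{dn^2\log h}\|f\|.
\]
\end{thmA}

\begin{remark}
The group $\Gamma_t$ can be thin. If $t_i=z^{ei}$ and $n\ge4$, the identity $t_1t_3=t_2^2$ imposes a linear relation on linking numbers. So $\Gamma_t$ has infinite index in $P_n$, even modulo the center.
\end{remark}

\begin{remark}
We do not expect the exponent $14$ to be optimal. We also do not answer the Question for families of unbounded exponent, where the number field and the radii above vary with $G$. In particular, our results say nothing about the expansion conjecture of Bourgain, Gamburd and Sarnak \cite{BGS}, which concerns the groups $\SL_2(\bF_p)$.
\end{remark}

\begin{remark}
Bost \cite{Bos}, extending work of Ihara \cite{Iha}, used the arithmetic Hodge index theorem and potential theory to prove connectedness and Lefschetz theorems for arithmetic surfaces; see also \cite{BC}. Our \S\ref{sec:heights} applies the same tools to obtain a Poincar\'e inequality. K\"uhn \cite{Kuh} related heights of cuspidal divisors to the scattering constants of modular curves. The gluing in \S\ref{sec:hurwitz} follows the patching method of Harbater \cite{Har} and the study of maximally degenerate curves by Ihara and Nakamura \cite{IN}. We carry it out in full because we need constants independent of $n$. For towers with a split fiber over a fixed curve, see the recent work of Keller--Pagano \cite{KP} and Chenal \cite{Che}.
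\end{remark}

\subsection{Organization of the paper}
In \S\ref{sec:hurwitz} we recall the Hurwitz space and show that its pullback along an $e$-degenerate tuple splits over explicit discs. In \S\ref{sec:heights} we prove a Poincar\'e inequality for covers of the line that split in this way. In \S\ref{sec:gap} we apply it to a test function built from an almost invariant vector, and deduce the three theorems. The Appendix constructs an $e$-degenerate tuple of polynomial size whose monodromy is all of $P_n$ modulo the center.

\subsection{Notation and Conventions}
Number fields are subfields of $\bC$. For a place $v$ of a number field $K$, the absolute value $|\cdot|_v$ extends a standard one on $\bQ$, and $n_v=[K_v:\bQ_v]$. Nonarchimedean analytic spaces are those of Berkovich. A cover \emph{splits} over a subspace if its restriction there is a disjoint union of sections. Torsors need not be connected.

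Representations are real and finite dimensional. For a finite set $\Omega$, the norm on $\bR^\Omega$ is given by $\|\beta\|^2=\sum_x\beta(x)^2$. For a Lipschitz function $\varphi$ on a compact Riemann surface, $\cD(\varphi)=\int|\nabla\varphi|^2$ is its Dirichlet integral, which depends only on the conformal structure.

\section{Hurwitz spaces near a maximal degeneration}\label{sec:hurwitz}

In this section we fix $e\ge2$ and a finite group $G$ of exponent dividing $e$. We construct a number field and a collection of radii that depend only on $e$, and show that they control the Hurwitz space of $G$ for every $n$.

\subsection{The Hurwitz space}
Let $\Conf_n$ be the $\bQ$-variety of ordered $n$-tuples of distinct points of $\bA^1$. We use the following standard fact; see \cite[XIII, Cor.~2.9]{SGA1} and \cite{FV}.

\begin{thm}\label{thm:hurwitz}
There is a finite \'etale cover $\Hur_n(G)\to\Conf_n$ with the following properties.
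\begin{enumerate}
\item Let $F$ be a field of characteristic zero and $P\in\Conf_n(F)$. The geometric fiber over $P$ is the $\Gal(\ol F/F)$-set of isomorphism classes of $G$-torsors over $\bA^1_{\ol F}-P$.
\item Over $\bC$, the monodromy is the Hurwitz action of $P_n$ on $G^n/G$. In particular the degree is $|G^n/G|$.
\end{enumerate}
\end{thm}

\subsection{A universal three-point cover}
Let $x$ be the coordinate on $\bP^1$. The group $\pi_1(\bP^1(\bC)-\{0,1,\infty\})$ is free on the counterclockwise circles $|x|=1/2$ and $|x|=2$, joined along the negative real axis. By Zelmanov's solution of the restricted Burnside problem \cite{Zel}, it has a largest finite quotient $D$ of exponent dividing $e$. Let $a_0,a_\infty\in D$ be the images of the two circles. They have order $e$, and
\begin{equation}\label{eq:free}
\Hom(D,G)\longrightarrow G^2,\qquad\psi\longmapsto(\psi(a_\infty),\psi(a_0))
\end{equation}
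is a bijection. This is our only use of \cite{Zel}. For a single group $G$ one may instead divide the free group by the intersection of the kernels of its homomorphisms to $G$, with $e$ the exponent of $G$.

Let $W\to\bP^1$ be the connected $D$-cover defined by this quotient. Choose a section of $W$ and a branch $y$ of $x^{1/e}$ over the negative real axis. Expanding at the two ends of the axis embeds the function field of $W$ in the Laurent series in $y$, and also in the Laurent series in $1/y$. With $\zeta=\exp(2\pi i/e)$, the substitution $y\mapsto\zeta y$ induces $a_0$ in the first case and $a_\infty$ in the second. Fix a number field $K\ni\zeta$ over which $W$, the action of $D$ and both embeddings are defined.

\begin{lemma}\label{lem:kummer}
For each finite place $v$ of $K$ there is an $r_v\in|K_v^\times|$, with $r_v\le1$ and with $r_v=1$ for almost all $v$, such that the two embeddings define analytic maps from the Kummer cover $y^e=x$ to $W$ over the discs
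\[
|x|_v<r_v\qquad\text{and}\qquad|x|_v>1/r_v .
\]
These maps are equivariant for $\zeta\mapsto a_0$ and $\zeta\mapsto a_\infty$ respectively. Over each of the two discs, $W$ is a disjoint union of copies of the Kummer cover. The same holds for the trivial absolute value on $K$, with radius $1$.
\end{lemma}

\begin{proof}
Take finitely many generators of the coordinate ring of the preimage of $\bA^1$ in $W$. Their expansions in $K[\![y]\!]$ are algebraic over $K(y)$. By Eisenstein's theorem \cite{DvdP}, they have positive radius of convergence at every $v$ and integral coefficients at almost every $v$. This gives the first map, and the second is obtained in the same way. For the trivial absolute value, convergence is automatic.

The equivariance holds formally, hence analytically. Over each punctured disc, the $D$-torsor $W$ is therefore induced from the Kummer torsor along an injection $\mu_e\to D$. Normalization extends this description across the center.
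\end{proof}

\subsection{Patching}
We now show that when the branch points lie at widely separated scales, no extension of the ground field is needed to define any $G$-torsor.

\begin{prop}\label{prop:patching}
Give $K$ either the absolute value of a finite place or the trivial one, and let $r$ be the corresponding radius from Lemma~\ref{lem:kummer}. Let $F$ be a complete nonarchimedean valued extension of $K$. Let $n\ge3$ and $t_1,\dots,t_{n-1}\in F^\times$, and suppose that each ratio $t_{i+1}/t_i$ is an $e$-th power in $F$ of absolute value less than $r^2$. Then every point of $\Hur_n(G)$ above $(0,t_1,\dots,t_{n-1})$ is $F$-rational.
\end{prop}

\begin{proof}
For $1\le i\le n-1$ put $x_i=x/t_i$ and
\[
U_i=\{\,|t_{i+1}|/r<|x|<r|t_{i-1}|\,\},
\]
omitting the upper bound if $i=1$ and the lower bound if $i=n-1$. These open sets cover the analytic projective line over $F$, and $t_i$ lies only in $U_i$. Only consecutive ones meet, and $U_i\cap U_{i+1}$ is the nonempty annulus
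\[
A_i=\{\,|x_i|<r,\ |x_{i+1}|>1/r\,\}.
\]

Let $W_i\to U_i$ be the pullback of $W$ by $x_i$. It is geometrically connected. Indeed, by Lemma~\ref{lem:kummer} it is obtained from the connected curve $W$ by removing a closed disc from each of finitely many disjoint open discs, and what remains of each open disc is a connected annulus.

Choose an $e$-th root of each $t_{i+1}/t_i$. This identifies the $\mu_e$-torsors $y^e=x_i$ and $y^e=x_{i+1}$ over $A_i$, and we call the resulting torsor $\widetilde A_i$. Lemma~\ref{lem:kummer} gives maps
\begin{equation}\label{eq:glue}
W_i\longleftarrow\widetilde A_i\longrightarrow W_{i+1},
\end{equation}
which are equivariant for $\zeta\mapsto a_0$ and $\zeta\mapsto a_\infty$ respectively.

Now take $g=(g_0,\dots,g_{n-1})\in G^n$. By \eqref{eq:free} there are homomorphisms $\psi_i:D\to G$ with $\psi_i(a_\infty)=g_{i-1}$ and $\psi_i(a_0)=g_i$. Let $T_i\to U_i$ be the branched $G$-cover induced from $W_i$ along $\psi_i$. By \eqref{eq:glue}, both $T_i$ and $T_{i+1}$ restrict over $A_i$ to the torsor induced from $\widetilde A_i$ along $\zeta\mapsto g_i$. So the $T_i$ glue to a finite analytic cover of $\bP^1_F$ with an action of $G$. By GAGA it is algebraic, and it restricts to a $G$-torsor $T(g)$ over $\bA^1_F-\{0,t_1,\dots,t_{n-1}\}$.

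Suppose that $T(g)$ and $T(g')$ are isomorphic over $\ol F$. Both are canonically trivialized over $W_i$ with the points above $0,t_i,\infty$ removed, and this space is still geometrically connected. So there the isomorphism is given by a single element $c_i\in G$, which conjugates $\psi_i$ to $\psi_i'$. By the definition of the gluing, the trivializations over $W_i$ and $W_{i+1}$ agree on $\widetilde A_i$. Thus $c_i=c_{i+1}$, and the tuples $g$ and $g'$ are simultaneously conjugate.

We have produced at least $|G^n/G|$ geometrically distinct torsors defined over $F$. By Theorem~\ref{thm:hurwitz} they account for the whole fiber.
\end{proof}

\subsection{Splitting over discs}
For a finite place $v$ of $K$, put
\begin{equation}\label{eq:rho}
\rho_v=|e|_v^2\,r_v^2 .
\end{equation}
These numbers depend only on $e$, and almost all of them equal $1$.

\begin{cor}\label{cor:split}
Let $t$ be an $e$-degenerate tuple, let $\ol\Gamma$ be the image of $\Gamma_t$ in $\Sym(G^n/G)$, and let $\Omega$ be a transitive $\ol\Gamma$-set. The branched cover of the $z$-line with monodromy $\Omega$ has a smooth projective model $Y\to\bP^1_K$ such that:
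\begin{enumerate}
\item it is unramified outside $Z_t\cup\{\infty\}$, and every point above $z=0$ is $K$-rational;
\item for every finite place $v$, it splits over the disc $|z|_v<\rho_v$ over $K_v$.
\end{enumerate}
\end{cor}

\begin{proof}
Let $\cH$ be the pullback of $\Hur_n(G)$ along $z\mapsto(0,t_1(z),\dots,t_{n-1}(z))$. Write $t_i=z^{ei}u_i$ with $u_i\in1+z\bZ[z]$. Each $u_i$ is an $e$-th power in $K(\!(z)\!)$, so Proposition~\ref{prop:patching} applies to this field with its $z$-adic absolute value. Hence $\cH$ splits over $K(\!(z)\!)$. It therefore extends to a finite \'etale cover of $U=\bA^1_K-Z_t$ whose fiber over $0$ consists of $K$-points.

Let $v$ be a finite place, and let $F$ be the completed residue field of any point of the analytic disc $|z|_v<\rho_v$ other than the origin. In $F$ we have $|u_i-1|\le|z|<|e|_v^2$, so $u_i$ has absolute value $1$ and is an $e$-th power by Hensel's lemma. Also $|t_{i+1}/t_i|=|z|^e<r_v^2$. Thus the point lies in $U$, and Proposition~\ref{prop:patching} applies to $F$.

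So $\cH$ is finite \'etale over the disc, and it induces trivial extensions of completed residue fields at all points. Such a map is a local isomorphism \cite[Theorem 3.4.1]{Ber93}, hence a topological covering. The disc is simply connected \cite[\S4.2]{Ber90}, so $\cH$ splits over it.

Finally, $\pi_1(U,0)$ is generated by the geometric fundamental group together with the Galois group of the point $0$, and the latter acts trivially on the fiber of $\cH$. So the Galois closure of $\cH\to U$ is geometrically connected with group $\ol\Gamma$. It is a component of a fiber power of $\cH$, and so it has properties (1) and (2). These pass to its quotient by a point stabilizer of $\Omega$, and we let $Y$ be the smooth compactification of that quotient.
\end{proof}

\section{Heights and Dirichlet integrals}\label{sec:heights}

In this section $K$ is any number field and $z:Y\to\bP^1_K$ is a finite map from a smooth projective geometrically connected curve. We assume that the fiber $\Omega=z^{-1}(0)$ consists of $\deg z$ distinct $K$-points. We also assume given numbers $0<\rho_v\le1$, almost all equal to $1$, such that:
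\begin{itemize}
\item for finite $v$, we have $\rho_v\in|K_v^\times|$, and $Y$ splits over the open disc $|z|_v<\rho_v$ over $K_v$;
\item for archimedean $v$, the cover is unramified over the closed disc $|z|_v\le\rho_v$.
\end{itemize}
Put
\begin{equation*}
L=\sum_vn_v\log(1/\rho_v).
\end{equation*}
We will show that $L$ alone bounds a Poincar\'e constant of $Y(\bC)$.

\subsection{N\'eron's local functions}
Let $E$ be a $K$-rational divisor of degree zero on $Y$. For each place $v$ there is a function $g_{E,v}$ on the complement of the support of $E$ in $Y(K_v)$, defined up to an additive constant.

For archimedean $v$, it is the harmonic function on the corresponding Riemann surface with a singularity $-m\log|w|$ at each point of multiplicity $m$ in $E$, where $w$ is a local coordinate.

For finite $v$, take a regular proper model over $\cO_v$. Let $\cE$ be the closure of $E$, and let $\Phi$ be a vertical $\bQ$-divisor such that $\cE+\Phi$ has degree zero on every component of the special fiber. If $\pi_v$ is a uniformizer and $\ol y$ is the closure of a point $y$, then
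\begin{equation}\label{eq:neron}
g_{E,v}(y)=\big((\cE+\Phi)\cdot\ol y\big)\log|\pi_v|_v^{-1}.
\end{equation}

Up to constants, $g_{E,v}$ is additive in $E$, and $g_{\dv u,v}=-\log|u|_v$. We need the following form of the arithmetic Hodge index theorem; see \cite{Gro} for an exposition.

\begin{thm}[N\'eron, Faltings, Hriljac \cite{Ner,Fal,Hri}]\label{thm:hodge}
Let $E=\sum_xm_x[x]$ be a divisor of degree zero supported on $K$-points. Let $E'$ be a linearly equivalent $K$-rational divisor whose support is disjoint from that of $E$. Then
\[
\sum_vn_v\sum_xm_x\,g_{E',v}(x)\le0 .
\]
The left side is a negative multiple of the N\'eron--Tate height of the class of $E$.
\end{thm}

Let $\alpha:\Omega\to\bZ$ have sum zero, and put $E=\sum_x\alpha(x)[x]$. Define
\[
c_{x,v}=\lim_{y\to x}\big(g_{E,v}(y)+\alpha(x)\log|z(y)|_v\big),\qquad
\varepsilon_v(\alpha)=\sum_{x\in\Omega}\alpha(x)\,c_{x,v}.
\]
The number $\varepsilon_v(\alpha)$ does not depend on the additive constant.

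\begin{lemma}\label{lem:global}
We have $\sum_vn_v\varepsilon_v(\alpha)\le0$.
\end{lemma}

\begin{proof}
By weak approximation, choose $u\in K(Y)$ with expansion $z^{\alpha(x)}(1+O(z))$ at every $x\in\Omega$. Then $E'=E-\dv u$ avoids $\Omega$, and $g_{E',v}=g_{E,v}+\log|u|_v$ takes the value $c_{x,v}$ at $x$. Now apply Theorem~\ref{thm:hodge}.
\end{proof}

\subsection{Local lower bounds}
We bound each term of this sum from below.

\begin{lemma}\label{lem:finite}
If $v$ is finite, then $\varepsilon_v(\alpha)\ge\|\alpha\|^2\log\rho_v$.
\end{lemma}

\begin{proof}
Choose $\varpi\in K_v$ with $|\varpi|_v=\rho_v$, and put $w=z/\varpi$. Let $\cY$ be the normalization in $Y_{K_v}$ of the projective line over $\cO_v$ with coordinate $w$.

Take a function on $Y_{K_v}$ that is integral over $\cO_v[w]$. On any sheet over $|w|<1$ it restricts to an analytic function bounded by $1$, that is, to an element of $\cO_v[\![w]\!]$. So the base change of $\cY$ to $\cO_v[\![w]\!]$ has $\deg z$ distinct sections. This base change is finite, and it is normal by excellence. It is therefore the disjoint union of those sections.

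It follows that the closures $\ol x$ of the points $x\in\Omega$ are disjoint, lie in the smooth locus of $\cY$, and have local equation $w=0$. Resolve the singularities of $\cY$ without changing its regular locus \cite{Lip}. For $y$ close to $x$, formula \eqref{eq:neron} on the resulting model reads
\[
g_{E,v}(y)=-\alpha(x)\log|w(y)|_v+(\Phi\cdot\ol x)\log|\pi_v|_v^{-1}.
\]
Thus $\varepsilon_v(\alpha)=\|\alpha\|^2\log\rho_v+(\Phi\cdot\cE)\log|\pi_v|_v^{-1}$. Finally $\Phi\cdot\cE=-\Phi\cdot\Phi\ge0$, because the intersection form on vertical divisors is negative semidefinite.
\end{proof}

For archimedean $v$, let $Y_v$ be the corresponding Riemann surface. Let $D_x\subset Y_v$ be the sheet over $|z|\le\rho_v$ that contains $x$, and let $\mu_x$ be the uniform probability measure on its boundary.

\begin{lemma}\label{lem:arch}
If $v$ is archimedean, there is a Lipschitz function $u_{\alpha,v}$ on $Y_v$ such that
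\[
\varepsilon_v(\alpha)=\|\alpha\|^2\log\rho_v+\frac1{2\pi}\cD(u_{\alpha,v}),
\]
and such that every Lipschitz function $\varphi$ on $Y_v$ satisfies
\begin{equation}\label{eq:green}
\int_{Y_v}\nabla u_{\alpha,v}\cdot\nabla\varphi=2\pi\sum_x\alpha(x)\int\varphi\,d\mu_x .
\end{equation}
\end{lemma}

\begin{proof}
Let $g_0$ equal $\alpha(x)\log(\rho_v/|z|)$ on $D_x$, and let it vanish outside these discs. Put $u=u_{\alpha,v}=g_{E,v}-g_0$. The singularities cancel, so $u$ is Lipschitz, and its distributional Laplacian is $-2\pi\sum_x\alpha(x)\mu_x$. This gives \eqref{eq:green}.

Since $u$ is harmonic inside $D_x$, we have $\int u\,d\mu_x=u(x)=c_{x,v}-\alpha(x)\log\rho_v$. Taking $\varphi=u$ in \eqref{eq:green} gives the first formula.
\end{proof}

\subsection{A Poincar\'e inequality}

\begin{prop}\label{prop:poincare}
Let $\beta\in\bR^\Omega$ have sum zero. Let $\varphi$ be a Lipschitz function on $Y(\bC)$ which equals $\beta(x)$ on $D_x$ for every $x\in\Omega$. Then
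\[
2\pi\|\beta\|^2\le L\,\cD(\varphi).
\]
\end{prop}

\begin{proof}
Let $v_0$ be the place given by $K\subset\bC$, and let $\alpha:\Omega\to\bZ$ have sum zero. Insert Lemmas~\ref{lem:finite} and~\ref{lem:arch} into Lemma~\ref{lem:global}, and discard the Dirichlet integrals at places other than $v_0$. Since $n_{v_0}\ge1$, we get
\[
\cD(u_{\alpha,v_0})\le2\pi L\|\alpha\|^2 .
\]
By \eqref{eq:green} and the Cauchy--Schwarz inequality,
\[
4\pi^2\langle\alpha,\beta\rangle^2\le\cD(u_{\alpha,v_0})\,\cD(\varphi)\le2\pi L\|\alpha\|^2\,\cD(\varphi).
\]
By homogeneity and density, the inequality between the outer terms holds for every real $\alpha$ of sum zero. Take $\alpha=\beta$.
\end{proof}

\section{The spectral gap}\label{sec:gap}

To use Proposition~\ref{prop:poincare}, we must extend an almost invariant function on the fiber to a function with small Dirichlet integral. The branch points may be very close to one another, so we give a construction whose estimate does not involve the distances between them.

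\subsection{A test function}
Let $R\ge1$ and $\rho=1/(4R)$. Let $Z$ be a set of $s\ge1$ points in the annulus $1/R\le|z|\le R$, and fix $z_0$ with $|z_0|\le\rho$. Let $Y\to\bP^1(\bC)$ be a finite branched cover, possibly disconnected, which is unramified outside $Z\cup\{\infty\}$. The group $\pi_1(\bC-Z,z_0)$ acts on the set $\Omega$ of sheets over $|z|\le\rho$. By a \emph{quadrilateral} we mean a loop in $\bC-Z$, based at $z_0$, made of at most four straight segments.

\begin{lemma}\label{lem:test}
There is an absolute constant $C\ge1$ with the following property. Let $\beta\in\bR^\Omega$ satisfy $\|\gamma\beta-\beta\|\le\delta$ for every quadrilateral $\gamma$, and let $\Lambda\ge\log(4R)$. Then there is a Lipschitz function $\varphi$ on $Y$, equal to $\beta(x)$ on each sheet $x\in\Omega$, with
\[
\cD(\varphi)\le Cs\left(\frac{\|\beta\|^2}{\Lambda}+\delta^2\Lambda\right).
\]
\end{lemma}

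\begin{proof}
All implied constants are absolute. Over $\bC-Z$ we regard functions on $Y$ as sections of the flat Euclidean bundle with fiber $\bR^\Omega$. Let $\eta(z)$ be the distance from $z$ to $Z$.

For almost every $w$, the segment $[z_0,w]$ avoids $Z$. Transporting $\beta$ along it gives a flat section $\beta_w$ over the open disc with center $w$ and radius $\eta(w)$. Put
\[
k(z,w)=\frac{12}{\pi\eta(z)^2}\max\Big(0,\,1-\frac{2|w-z|}{\eta(z)}\Big),\qquad
\varphi_1(z)=\int_\bC k(z,w)\,\beta_w(z)\,dA(w).
\]
The integrand is defined, since $|w-z|<\eta(z)/2$ implies $|w-z|<\eta(w)$. We have $\int k\,dA(w)=1$, and hence $\|\varphi_1(z)\|\le\|\beta\|$.

Because $\eta$ is $1$-Lipschitz, $\varphi_1$ is locally Lipschitz, and for almost every $z$ we have
\[
\int\nabla_zk\,dA(w)=0,\qquad\int|\nabla_zk|\,dA(w)\ll1/\eta(z).
\]
Any two of the vectors $\beta_w(z)$ and $\beta_{w'}(z)$ in the integral differ by the monodromy of the quadrilateral with vertices $z_0,w,z,w'$. They are therefore within $\delta$ of each other, and so
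\begin{equation}\label{eq:grad}
\|\nabla\varphi_1(z)\|\ll\delta/\eta(z).
\end{equation}
If $|z|\le\rho$, then $\eta(z)\ge3\rho$. So $z_0$ and every relevant $w$ lie in the open disc with center $z$ and radius $\eta(z)$, which avoids $Z$. Hence $\varphi_1(z)=\beta$ for such $z$.

Next we cut off near $Z$ and $\infty$. Put $\theta(\xi)=\max(0,2+\Lambda^{-1}\log\xi)$ and
\[
\chi(z)=\min\big(1,\theta(\eta(z)),\theta(1/|z|)\big).
\]
Since $\exp(-\Lambda)\le\rho$, we have $\chi=1$ on $|z|\le\rho$. The function $\chi$ is supported in the compact set
\[
A=\{\eta(z)\ge\exp(-2\Lambda),\ |z|\le\exp(2\Lambda)\},
\]
and
\[
\int_A\frac{dA(z)}{\eta(z)^2}\le\sum_{a\in Z}\int_A\frac{dA(z)}{|z-a|^2}\ll s\Lambda,\qquad
\int_{A\cap\{|z|\ge1\}}\frac{dA(z)}{|z|^2}\ll\Lambda .
\]
These bounds give $\int|\nabla\chi|^2\ll s/\Lambda$. Together with \eqref{eq:grad}, they also give $\int_A\|\nabla\varphi_1\|^2\ll s\Lambda\delta^2$. So $\varphi=\chi\varphi_1$, extended by zero, has the required properties.
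\end{proof}

\subsection{Proof of Theorem~\ref{thm:C}}\label{ss:proofC}
We keep the notation of the theorem and set $t_0=0$. Each $t_i-t_j$ with $i\ne j$ is a nonzero integer polynomial with coefficients of absolute value at most $2h$. By Cauchy's bound, $Z_t$ lies in the annulus $1/R\le|z|\le R$, where $R=2h+1$. Its cardinality $s$ is at most $dn^2$. Take $z_0$ real with $0<z_0\le\rho=1/(4R)$.

\begin{lemma}\label{lem:length}
A quadrilateral in $\bC^\times-Z_t$ gives an element of $\Gamma_t$ of length at most $2dn^2$ in the Artin generators.
\end{lemma}

\begin{proof}
Translate the $n$ moving points $t_i(z)$ by small generic real constants $\epsilon_i$. This does not change the braid. Along a segment, $\operatorname{Re}(t_i-t_j)+\epsilon_i-\epsilon_j$ is a nonzero real polynomial of degree at most $d$ in the parameter. By genericity its zeros are simple, avoid the endpoints, and differ from those of the other pairs. Projection to the real axis thus gives a braid diagram with at most $4d\binom n2$ crossings.
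\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:C}]
The representation $V$ embeds isometrically in a sum of copies of the regular representation of the image of $B_n$ in $\Sym(G^n/G)$. So we may assume that $V=\bR^\Omega$, where $\Omega$ is a finite set on which this image acts. The hypothesis then says that $f$ has sum zero on each $\Gamma_t$-orbit.

Let $Y$ be the cover with monodromy $\Omega$. Its components correspond to the $\Gamma_t$-orbits, and Corollary~\ref{cor:split} applies to each of them. If $Z_t$ is empty, then $Y$ is trivial and $f=0$. So assume that $s\ge1$.

Use the radii \eqref{eq:rho} at the finite places of $K$, and put $\rho_v=\rho$ at the archimedean ones. The set $Z_t$ is the same for every embedding of $K$, since the $t_i$ have integer coefficients. So every component of $Y$ satisfies the hypotheses of \S\ref{sec:heights}, with the same value of $L$. Since $K$ and the finite radii depend only on $e$, we have
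\[
\log(4R)\le L=O_e(\log h).
\]

Let $\delta$ be the largest value of $\|\gamma f-f\|$ over all quadrilaterals $\gamma$. Apply Lemma~\ref{lem:test} with $\beta=f$ and $\Lambda=CsL$. Summing Proposition~\ref{prop:poincare} over the components of $Y$ gives
\[
2\pi\|f\|^2\le L\,\cD(\varphi)\le\|f\|^2+(CsL)^2\delta^2 .
\]
Hence
\[
\delta\ge\frac{\|f\|}{CsL}\ge\frac{c\,\|f\|}{dn^2\log h},
\]
where $c>0$ depends only on $e$. A quadrilateral attaining $\delta$ can be perturbed to avoid $0$ without changing its class in $\pi_1(\bC-Z_t,z_0)$. Lemma~\ref{lem:length} now bounds the length of the corresponding element of $\Gamma_t$.
\end{proof}

\subsection{Finishing the Proof}\label{ss:finish}
Theorem~\ref{thm:C} concerns tuples up to conjugation, so we first compare the two actions. Let $\tau\in P_n$ be the full twist. It has length $n(n-1)$ and generates the center of both $B_n$ and $P_n$. In Artin's action on $F_n=\langle x_1,\dots,x_n\rangle$, every braid fixes $w=x_1\cdots x_n$, and $\tau$ is conjugation by $w^{\pm1}$. In particular $\tau^e$ acts trivially on $G^n=\Hom(F_n,G)$.

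\begin{lemma}\label{lem:inner}
If $G$ has exponent dividing $e$, there is a finite group $G'$ of exponent dividing $2e$ such that every braid acting trivially on $(G')^n/G'$ acts on $G^n$ as a power of $\tau$.
\end{lemma}

\begin{proof}
Let $N$ be the intersection of the kernels of all homomorphisms $F_n\to G$. Put $Q=F_n/N$ and $G'=F_n/N^2$, where $N^2$ is generated by the squares in $N$. Then $G'$ is finite of exponent dividing $2e$.

Suppose that a braid $\gamma$ fixes the class of the quotient map $F_n\to G'$. Then $\gamma$ acts on $G'$ as conjugation by some element $g$. Since $\gamma$ fixes $w$, this element centralizes the image of $w$.

Choose a basis of $F_n$ containing $w$, and identify $N/N^2$ with the first homology modulo $2$ of the corresponding Cayley graph of $Q$. Let $m$ be the order of $w$ in $Q$. Then $w^m$ is the cycle of $w$-edges through the coset $\langle w\rangle$, and its conjugate by $g$ is the cycle of $w$-edges through $g\langle w\rangle$. These two classes are equal, so the image of $g$ in $Q$ lies in $\langle w\rangle$. Hence $\gamma$ acts on $Q$, and so on $\Hom(Q,G)=G^n$, as a power of $\tau$.
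\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
Let $\delta=\max_i\|\sigma_if-f\|$. Decompose $V=V_0\oplus V_1\oplus V_2$ orthogonally, where $V_0=V^{P_n}$ and $V_0\oplus V_1=V^{\tau}$. The summands are $B_n$-stable. So a braid of length $\ell$ moves each component $f_j$ of $f$ by at most $\ell\delta$.

The action on $V_0$ factors through $S_n$, and the average of $f_0$ over $S_n$ is zero. Every permutation has length at most $n^2$, so $\|f_0\|\le n^2\delta$. Similarly, the average of $\tau^jf_2$ over $0\le j<e$ is zero, so $\|f_2\|\le en^2\delta$.

By Lemma~\ref{lem:inner}, the representation $V_1$ factors through the action on $(G')^n/G'$. Let $t$ be the $2e$-degenerate tuple given by Lemma~\ref{lem:explicit}, for which $d=2en+1$ and $h=28n^6$. Since $\Gamma_t$ and $\tau$ generate $P_n$, the space $V_1$ has no nonzero $\Gamma_t$-invariant vector. Theorem~\ref{thm:C}, applied with $2e$ and $G'$, gives
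\[
2dn^2\delta\ge\frac{c}{dn^2\log h}\|f_1\| .
\]
Thus $\|f_1\|=O_e(n^6\log n)\,\delta$. Adding the three estimates proves the theorem.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
Let $f$ be a function of sum zero on $H_n(G)$. By Theorem~\ref{thm:B},
\[
\langle\Delta f,f\rangle=\frac1{2(n-1)}\sum_i\|\sigma_if-f\|^2\ge\frac{c^2}{2n^{13}(\log n)^2}\|f\|^2 .
\]
The theorem follows, since $(\log n)^2\le n$.
\end{proof}

\appendix
\section{An explicit degenerating family}

\subsection{Details for the Proof of Theorem~\ref{thm:B}}
We use Zariski's theorem in the following form \cite[Chapter 4, \S3]{Dim}. If a line in complex projective space meets a reduced hypersurface of degree $m$ in exactly $m$ points, then the fundamental group of the punctured line surjects onto that of the complement of the hypersurface.

\begin{lemma}\label{lem:explicit}
For all $e\ge2$ and $n\ge3$ there is an $e$-degenerate tuple $t$, with degrees at most $en+1$ and coefficients of absolute value at most $28n^6$, such that $\Gamma_t$ and $\tau$ generate $P_n$.
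\end{lemma}

\begin{proof}
We first choose integers $b_0=0,b_1,\dots,b_{n-1}$ in $[0,n^3]$ such that the slopes $(b_i-b_j)/(i-j)$, for $j<i$, are all distinct. This can be done one integer at a time. When $b_i$ is chosen, at most $i\binom i2$ values make a new slope equal to an old one, and at most $\binom i2$ values make two new slopes equal. The total is less than $n^3$.

Put $\ell_i(z)=i(z-3n^3)-b_i$, so that $\ell_0=0$. The difference $\ell_i-\ell_j$ vanishes only at
\[
z_{ij}=3n^3+\frac{b_i-b_j}{i-j}.
\]
These $\binom n2$ points are distinct rational numbers with denominators less than $n$, so they are more than $1/n^2$ apart. They lie within $n^3$ of $3n^3$.

Modulo translation and scaling, $\Conf_n(\bC)$ is the complement of $\binom n2$ hyperplanes in $\bP^{n-2}(\bC)$, and its fundamental group is $P_n/\langle\tau\rangle$. The map $z\mapsto(\ell_0(z),\dots,\ell_{n-1}(z))$ parametrizes a line which meets these hyperplanes in distinct points. Let
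\[
X=\{\,z:\ |z-3n^3|\le2n^3,\ |z-z_{ij}|\ge1/(3n^2)\text{ for all }j<i\,\}.
\]
This is a deformation retract of $\bC-\{z_{ij}\}$. By Zariski's theorem, $\pi_1(X)$ surjects onto $P_n/\langle\tau\rangle$.

Now define
\[
t_i(z)=z^{ei}+7n^2z^{en}\ell_i(z)\qquad(1\le i\le n-1).
\]
This tuple is $e$-degenerate and satisfies the stated bounds. On $X$ we have $|z|\ge1$. So any two of $0,z^e,\dots,z^{e(n-1)}$ differ by at most $2|z|^{en}$, whereas
\[
|7n^2z^{en}(\ell_i(z)-\ell_j(z))|\ge\tfrac73|z|^{en}\qquad(i\ne j).
\]
Hence $X\subset\bC^\times-Z_t$, and shrinking the terms $z^{ei}$ linearly to zero is a homotopy of maps $X\to\Conf_n(\bC)$. It ends at a scalar multiple of $(\ell_0,\dots,\ell_{n-1})$. Therefore $\Gamma_t$ surjects onto $P_n/\langle\tau\rangle$.
\end{proof}

\end{document}
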